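\documentclass[10pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ah}{\widehat{A}}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{THM}{Theorem}

\theoremstyle{definition}
\newtheorem{Ex}[Th]{Example}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\begin{document}

\title{Geometric genus and irregularity of projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

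\begin{abstract}
We determine the pairs of integers which occur as the irregularity $q$ and the geometric genus $p_g$ of a smooth complex projective variety of a given dimension $n \geq 2$. The only condition is that $p_g = 0$ or $p_g \geq q - 2n + 3$. For threefolds we also determine all the triples $(h^{1,0}, h^{2,0}, h^{3,0})$. The main step is a sharp lower bound for the number of sections of a twisted canonical bundle, in terms of the dimension of the Albanese image. It needs no assumption on the fibrations of the variety. It also gives $\chi(\omega_X) \geq q - 2n + 1$ for every variety of maximal Albanese dimension with $\chi(\omega_X) > 0$. For surfaces this is Beauville's inequality $p_g \geq 2q-4$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper is about the numbers $h^{p,0}(X)$ of linearly independent holomorphic $p$-forms on a smooth connected complex projective variety $X$. We ask which values these birational invariants can take when $n = \dim(X)$ is fixed. We answer the question in every dimension for the {\it irregularity} $q = h^{1,0}$ and the {\it geometric genus} $p_g = h^{n,0}$. In dimension three we answer it for all the $h^{p,0}$ at once.

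Let us first recall the situation for surfaces. A surface with $p_g > 0$ is not ruled, so it has $\chi(\cO_X) \geq 0$. Thus:
\begin{equation} \label{equ-surface}
p_g = 0 \quad \textup{or} \quad p_g \geq q-1,
\end{equation}
and there is no other restriction. For surfaces of general type the Castelnuovo-de Franchis inequality gives $p_g \geq 2q-3$ if there is no fibration over a curve of genus at least $2$. A. Beauville showed that without this assumption one still has $p_g \geq 2q-4$, that is, $\chi(\omega_X) \geq q-3$ (\cite{Beauville}).

In higher dimensions our question is part of the {\it construction problem} for Hodge numbers (\cite{Simpson-construction, KS, Schreieder}). S. Schreieder realized almost arbitrary Hodge numbers of one weight $k$ on varieties of dimension greater than $k$. Under further assumptions he realized the whole part of a Hodge diamond lying below the middle row. These results do not control $p_g$. M. Paulsen and S. Schreieder showed that there are no restrictions on a Hodge diamond modulo an integer, apart from its symmetries (\cite{PS}). The exact values are restricted, as \eqref{equ-surface} shows.

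We prove the following extension of \eqref{equ-surface}.

\begin{THM}[Corollary \ref{cor-pg} and Proposition \ref{prop-exist-pairs}] \label{THM-pairs}
Let $n \geq 2$ and $q, p_g \geq 0$ be integers. There is a smooth projective variety of dimension $n$ with irregularity $q$ and geometric genus $p_g$ if and only if:
$$p_g = 0 \quad \textup{or} \quad p_g \geq q - 2n + 3.$$
\end{THM}

For threefolds the remaining number $h^{2,0}$ can be included. Let $N_q$ denote the set of nonnegative integers which are either zero or at least $q-1$.

\begin{THM}[Theorem \ref{th-threefold} and Proposition \ref{prop-exist-triples}] \label{THM-triples}
Let $q, a, b \geq 0$ be integers. There is a smooth projective threefold with $(h^{1,0}, h^{2,0}, h^{3,0}) = (q,a,b)$ if and only if one of the following holds:
\begin{itemize}
\item[(1)] $a \in N_q$ and $b \in N_q$.
\item[(2)] $a \geq 1$ and $b - qa \in N_q$.
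\item[(3)] $b = q-2 \geq 1$, and $a = q-1$ or $a \geq 2q-4$.
\item[(4)] $b = q-3 \geq 1$ and $a = 2q-4$.
\end{itemize}
\end{THM}

The examples needed for these theorems are elementary. The difficulty lies in the lower bounds, and Theorem \ref{THM-pairs} rests on the next statement. Recall that the {\it Albanese dimension} of $X$ is the dimension of the image of its Albanese map.

\begin{THM}[Theorem \ref{th-main}] \label{THM-main}
Let $X$ have irregularity $q$ and Albanese dimension $d \geq 1$. Let $L$ be a torsion line bundle on $X$ with $H^0(X, \omega_X \otimes L) \neq 0$. Then:
$$h^0(X, \omega_X \otimes L) \geq q - 2d + 1.$$
\end{THM}

Here are three concrete consequences:
\begin{itemize}
\item If $d = n$ and $\chi(\omega_X) > 0$ then $\chi(\omega_X) \geq q - 2n+1$ (Corollary \ref{cor-chi}). Equality holds for the product of a curve of genus at least $2$ with $n-1$ curves of genus $2$. This extends Beauville's inequality to all dimensions.
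\item A threefold with $p_g > 0$ has $p_g \geq q-3$. If equality holds then $h^{2,0} = 2q-4$.
\item A threefold with $p_g = q-2 > 0$ can have arbitrarily large $h^{2,0}$, but $h^{2,0}$ never lies strictly between $q-1$ and $2q-4$.
\end{itemize}

The closest earlier results are of two kinds. G. Pareschi and M. Popa proved $\chi(\omega_X) \geq q-n$ for varieties of maximal Albanese dimension without irregular fibrations (\cite{PP-CdF}). Under a similar assumption R. Lazarsfeld and M. Popa obtained further inequalities from the Chern classes of bundles given by the BGG correspondence (\cite{LP}). When arbitrary fibrations are allowed, the smallest values of the invariants have been treated. C. Hacon and R. Pardini proved $q \leq 2n$ when $d = n$ and $\chi(\omega_X) = 1$ (\cite{HP}). J. Chen, Z. Jiang and Z. Tian studied the Albanese image when $p_g = 1$, and showed that then $q \leq 2d$ (\cite{CJT}). These two inequalities are the cases of Theorem \ref{THM-main} in which there is exactly one section. As far as we know the general case is new. We do not determine all the sequences $(h^{1,0}, \ldots, h^{n,0})$ for $n \geq 4$.

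To prove Theorem \ref{THM-main} we consider the bundle formed by the spaces $H^0(X, \omega_X \otimes L \otimes P)$, where $P$ varies in an open subset of $\Pic^0(X)$. Its top Chern form has a strict sign. On the other hand, its Chern character vanishes in degrees above $d$, up to classes supported on the cohomology jump loci. Those classes are what makes fibrations hard to handle. We remove all of them at once by multiplying with the Fourier transform of the class of the Albanese image.

The positivity of such Picard bundles goes back, for curves, to \cite{FL}. We also rely on Koll\'ar's theorems on direct images of canonical bundles, on generic vanishing theory, and on the formula of Bott and Chern for the top Chern form (\cite{BC}). All varieties are defined over $\C$.

\section{Subvarieties of abelian varieties} \label{sec-subvar}
This section contains three lemmas on subvarieties of an abelian variety $A$ of dimension $q$. We use translations to identify all the tangent spaces of $A$ with $T_0A$. For an irreducible subvariety $Y \subset A$ let $\langle Y \rangle$ be the abelian subvariety generated by $Y - Y$. We say that $Y$ {\it generates} $A$ if $\langle Y \rangle = A$. The image of an Albanese map has this property.

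\subsection{Invariant forms}
\begin{Lem} \label{lem-span}
An invariant holomorphic $1$-form which vanishes on the smooth locus of $Y$ vanishes on $\langle Y \rangle$.
\end{Lem}
\begin{proof}
For large $m$ the alternating sum map $Y^{2m} \to \langle Y \rangle$ is surjective, and the form pulls back to zero.
\end{proof}

\begin{Lem} \label{lem-wedge}
Suppose a smooth projective variety $X$ maps onto a $d$-dimensional subvariety $Y$ which generates $A$. Then $h^{p,0}(X) \geq q-p+1$ for $1 \leq p \leq d$.
\end{Lem}
\begin{proof}
Take general invariant holomorphic $1$-forms $\eta_1, \ldots, \eta_{p-1}$ with common kernel $H \subset T_0A$. It suffices to show that an invariant holomorphic $1$-form $\alpha$ with $\alpha \wedge \eta_1 \wedge \cdots \wedge \eta_{p-1} = 0$ on $Y$ vanishes on $H$. This is clear if $Y = A$, so assume $Y \neq A$.

Let $I$ be the projectivized tangent bundle of the smooth locus of $Y$, and let $Z$ be the closure of its image in $\PP(T_0A)$. By Lemma \ref{lem-span} the irreducible variety $Z$ spans $\PP(T_0A)$. Since $Y \neq A$, it strictly contains a linear space of dimension $d-1$. Hence $\dim(Z) \geq d > p-1$. By Bertini's theorem the preimage of $\PP(H)$ in $I$ is irreducible, and its image spans $\PP(H)$. For general $y \in Y$ the $\eta_i$ are independent on $T_yY$, so $\alpha$ vanishes on the nonzero space $T_yY \cap H$. Therefore $\alpha$ vanishes on $H$.
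\end{proof}

\subsection{The sum of a subvariety with itself}
\begin{Def}
For an abelian subvariety $K \subset A$ let $p_K: A \to A/K$ be the quotient map, and let $K^\perp = p_K^*\Pic^0(A/K)$. We put:
$$\delta(K) = \dim(Y) - \dim(p_K(Y)).$$
\end{Def}

The argument in the next lemma is a standard one (compare \cite{Debarre}).

\begin{Lem} \label{lem-sum}
If $\dim(Y+Y) < 2\dim(Y)$ then there is a nonzero abelian subvariety $K$ with $\dim(K) < 2\delta(K)$.
\end{Lem}
\begin{proof}
Let $K$ be the identity component of the stabilizer of $Y+Y$. Put $Y' = p_K(Y)$ and $Z = Y'+Y'$. The stabilizer of $Z$ in $A/K$ is finite.

We claim that the sum map $Y' \times Y' \to Z$ is generically finite. Suppose it is not. Then the fiber over a general $z \in Z$ has a component of positive dimension which meets the smooth locus of $Y' \times Y'$. Let $\Gamma \subset Y'$ be its first projection. At a general point of $\Gamma$ the tangent space of $Y'$, and hence that of $\Gamma$, lies in $T_zZ$. By Lemma \ref{lem-span} the tangent space of $\langle \Gamma \rangle \neq 0$ lies in $T_zZ$. There are only countably many abelian subvarieties. So a fixed nonzero one is tangent to $Z$ at a dense set of points, and therefore stabilizes $Z$. This contradiction proves the claim.

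It follows that $\dim(Y+Y) = \dim(K) + 2\dim(Y) - 2\delta(K)$. Thus $\dim(K) < 2\delta(K)$, and $K \neq 0$ because $\delta(0) = 0$.
\end{proof}

\section{Picard bundles} \label{sec-Picard}
Here we bound from below the Euler characteristic of a sheaf supported on a subvariety of $A$. The sheaf need not come from a canonical bundle. Throughout the section we use the following notation:
\begin{itemize}
\item[-] $Y \subset A$ is an irreducible subvariety of dimension $d \geq 1$ which generates $A$.
\item[-] $\cF$ is a torsion-free coherent sheaf on $Y$ of rank $r > 0$, regarded as a sheaf on $A$.
\item[-] $Y^\circ \subset Y$ is a dense smooth open subset on which $\cF$ is locally free.
\item[-] $\Ah = \Pic^0(A)$, and $\cP$ is the Poincar\'e bundle on $A \times \Ah$.
\item[-] $V^i(\cF) = \{ P \in \Ah \mid H^i(A, \cF \otimes P) \neq 0 \}$.
\item[-] $\mathcal{G} = R\,\textup{pr}_{2*}(\textup{pr}_1^*\cF \otimes \cP)$ is the Fourier-Mukai transform of $\cF$.
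\end{itemize}

\subsection{The Chern character} \label{subsec-ch}
The tangent space $T_0\Ah$ is the space of antilinear forms on $T_0A$. Choose linear coordinates $z_1, \ldots, z_q$ on $T_0A$. For suitably scaled dual coordinates $w_1, \ldots, w_q$ on $T_0\Ah$, the class $c_1(\cP)$ is represented by (\cite[Section 2.5]{BL}):
$$\ell = \ii \sum_k (dw_k \wedge d\bar{z}_k + dz_k \wedge d\bar{w}_k).$$
We give $\cP$ a hermitian metric with Chern form $\ell$. Each line bundle $\cP_y = \cP|_{\{y\} \times \Ah}$ is then flat.

A form of type $(s,s)$ on a complex vector space is {\it strongly positive} if it is a nonnegative combination of products of $s$ forms $\ii\,\psi \wedge \bar{\psi}$, with $\psi$ of type $(1,0)$. Such forms make up a closed convex cone which contains no line. Their products are strongly positive.

To $v \in T_0A$ we attach the invariant form $\psi_v = \sum_k \bar{v}_k\, dw_k$ on $\Ah$. Fix a flat K\"ahler metric on $A$. For $y \in Y^\circ$ let $v_1, \ldots, v_d$ be an orthonormal basis of $T_yY$, and put:
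\begin{equation} \label{equ-sigma}
\sigma = \int_{Y^\circ} (\ii\,\psi_{v_1} \wedge \bar{\psi}_{v_1}) \wedge \cdots \wedge (\ii\,\psi_{v_d} \wedge \bar{\psi}_{v_d}) \; d\textup{vol}(y).
\end{equation}
This is a nonzero strongly positive invariant $(d,d)$-form on $\Ah$.

\begin{Lem} \label{lem-sigma}
With the above notation:
\begin{itemize}
\item[(a)] $\ch_j(\mathcal{G}) = 0$ for $j > d$, and $\ch_d(\mathcal{G})$ is a nonzero multiple of $[\sigma]$.
\item[(b)] If $\delta(K) > 0$ then $\sigma$ restricts to zero on every translate of $K^\perp$.
\item[(c)] If $\dim(Y+Y) = 2d$ then $\sigma \wedge \sigma \neq 0$.
\end{itemize}
\end{Lem}
\begin{proof}
(a) By the Grothendieck-Riemann-Roch theorem:
$$\ch_j(\mathcal{G}) = \textup{pr}_{2*}\big(\ch_{q-j}(\cF) \cdot \ell^{2j}/(2j)!\big).$$
We have $\ch_{q-j}(\cF) = 0$ for $j > d$, and $\ch_{q-d}(\cF) = r[Y]$. Let $u_1, \ldots, u_d$ be the coordinates on $T_yY$ dual to $v_1, \ldots, v_d$. On $T_yY \times T_0\Ah$ we have:
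$$\ell = \ii \sum_j (\psi_{v_j} \wedge d\bar{u}_j + du_j \wedge \bar{\psi}_{v_j}),$$
and hence:
$$\frac{\ell^{2d}}{(2d)!} = (-1)^d \prod_{j=1}^d (\ii\,\psi_{v_j} \wedge \bar{\psi}_{v_j}) \wedge (\ii\, du_j \wedge d\bar{u}_j).$$
Integration over $Y$ gives (a).

(b) The differential of $p_K$ is not injective on $T_yY$. So the $\psi_{v_j}$ are linearly dependent on the tangent space of $K^\perp$, and the integrand in \eqref{equ-sigma} vanishes there.

(c) For general $y, y'$ we have $T_yY \cap T_{y'}Y = 0$. Thus $\sigma \wedge \sigma$ is the integral over $Y^\circ \times Y^\circ$ of strongly positive forms which are nonzero on an open set.
\end{proof}

\subsection{The second fundamental form}
Suppose $\chi = \chi(\cF)$ is positive. Let $U \subset \Ah$ be a nonempty Zariski open set which is disjoint from $V^i(\cF)$ for all $i > 0$. On $U$ the complex $\mathcal{G}$ is a vector bundle $S$ of rank $\chi$, with fibers $H^0(Y, \cF \otimes P)$. For a finite set $\Sigma \subset Y^\circ$ consider the bundle:
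$$N = \bigoplus_{y \in \Sigma} \cF(y) \otimes \cP_y,$$
where $\cF(y)$ is the fiber of $\cF$ at $y$. After choosing hermitian metrics on the spaces $\cF(y)$, it is a flat hermitian bundle on $\Ah$. Evaluation of sections gives a map $S \to N|_U$.

\begin{Lem} \label{lem-sff}
Fix $P_0 \in U$. One can choose $\Sigma$ so that $S$ is a subbundle of $N|_U$ and its second fundamental form $T_{P_0}\Ah \otimes S_{P_0} \to (N/S)_{P_0}$ is injective.
\end{Lem}
\begin{proof}
Since $\cF$ is torsion-free, a nonzero section of $\cF \otimes P$ is nonzero at some point of $Y^\circ$. By Noetherian induction there is a finite set $\Sigma$ for which $S \to N|_U$ is injective on every fiber. This stays true if we enlarge $\Sigma$.

Let $s_1, \ldots, s_\chi$ be a holomorphic frame of $S$ near $P_0$. We regard the $s_\alpha$ as holomorphic sections of $\textup{pr}_1^*\cF \otimes \cP$ over the product of $Y^\circ$ with a neighborhood of $P_0$. Using the Chern connection of $\cP$, put:
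$$s_{k\alpha} = (\nabla_{\partial/\partial w_k} s_\alpha)|_{Y^\circ \times \{P_0\}}.$$
These are $C^\infty$ sections of $\cF \otimes P_0$ over $Y^\circ$. The formula for $\ell$ shows that, for a constant $c \neq 0$:
$$\bar{\partial} s_{k\alpha} = c\; d\bar{z}_k|_{Y^\circ} \otimes s_\alpha.$$

We claim that the $\chi + q\chi$ sections $s_\alpha$, $s_{k\alpha}$ of $\cF \otimes P_0$ are linearly independent. Applying $\bar{\partial}$ to a linear relation gives $\sum a_{k\alpha}\, d\bar{z}_k \otimes s_\alpha = 0$ on $Y^\circ$, where the $a_{k\alpha}$ are the coefficients of the $s_{k\alpha}$. In a local chart the first factors are antiholomorphic and the second are holomorphic. So the identity still holds when the two factors are evaluated at different points of the chart. The $dz_k$ are linearly independent on the chart by Lemma \ref{lem-span}, and so are the $s_\alpha$. Hence all the $a_{k\alpha}$ vanish, and the claim follows.

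Now enlarge $\Sigma$ so that these sections remain independent after evaluation on $\Sigma$. The second fundamental form sends $\partial/\partial w_k \otimes s_\alpha$ to the values of $s_{k\alpha}$ on $\Sigma$, taken modulo $S_{P_0}$. It is therefore injective.
\end{proof}

\subsection{How small can the rank be?}
\begin{Th}[Lower bound for the rank of a Picard bundle] \label{th-rank}
Suppose $\chi = \chi(\cF) > 0$. Let $T_1, \ldots, T_m$, with $m \geq 0$, be translates of abelian subvarieties of $\Ah$ whose union contains $V^i(\cF)$ for all $i > 0$. Let $\gamma$ be a strongly positive invariant $(s,s)$-form on $\Ah$ which restricts to zero on each $T_j$ and satisfies $\sigma \wedge \gamma \neq 0$. Then:
$$\chi \geq q - d - s + 1.$$
\end{Th}
\begin{proof}
Since $\gamma \neq 0$, the complement $U$ of the $T_j$ is nonempty. Take $P_0 \in U$ and choose $\Sigma$ as in Lemma \ref{lem-sff}. The subbundle $S$ is a section over $U$ of a Grassmann bundle of $N$. Resolving the closure of this section, we get a smooth projective variety $M$ and a morphism $\mu: M \to \Ah$ which is an isomorphism over $U$. The bundle $S$ extends to a subbundle $\tilde{S} \subset \mu^*N$. We omit $\mu^*$ in front of forms and classes.

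We first show that:
\begin{equation} \label{equ-vanish}
c_\chi(\tilde{S}) \cdot [\sigma] \cdot [\gamma] = 0 \quad \textup{in } H^*(M, \C).
\end{equation}
The classes of $\tilde{S}$ and $\mathcal{G}$ in the Grothendieck group of $M$ agree on $U$. So their difference is a combination of sheaves supported on $M \setminus U$. Hence $\ch(\tilde{S}) - \ch(\mathcal{G})$ is a combination of classes of irreducible subvarieties of $M \setminus U$ (\cite[Chapter 18]{Fulton}). Each of these subvarieties maps into some $T_j$, so its class is annihilated by $[\gamma]$. Thus:
$$[\gamma] \cdot \ch(\tilde{S}) = [\gamma] \cdot \ch(\mathcal{G}).$$
Newton's identity for the $\chi$ Chern roots of $\tilde{S}$ reads:
$$\sum_{i=0}^{\chi} (-1)^i\, (\chi+d-i)!\; c_i(\tilde{S}) \cdot \ch_{\chi+d-i}(\tilde{S}) = 0.$$
Multiply it by $[\gamma]$. By Lemma \ref{lem-sigma}(a) only the term with $i = \chi$ survives, and it gives \eqref{equ-vanish}.

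Next we compute the top Chern form of the dual bundle $\tilde{S}^*$ for the induced metric, following \cite{BC}. At a point of $M$ choose orthonormal bases of $\tilde{S}$ and of $\mu^*N/\tilde{S}$. The second fundamental form is then a matrix $(b_{j\alpha})$ of $(1,0)$-forms, with $1 \leq \alpha \leq \chi$. Because $N$ is flat, the curvature matrix of $\tilde{S}^*$ is, up to transposition, $\Theta_{\alpha\beta} = \sum_j b_{j\alpha} \wedge \bar{b}_{j\beta}$. For $J = (j_1, \ldots, j_\chi)$ put:
$$\varphi_J = \sum_{\tau} \sgn(\tau)\; b_{j_1 \tau(1)} \wedge \cdots \wedge b_{j_\chi \tau(\chi)},$$
where $\tau$ runs over the permutations of $1, \ldots, \chi$. Expanding the determinant gives:
\begin{equation} \label{equ-det}
\det(\ii\,\Theta) = \frac{1}{\chi!} \sum_J (\ii)^{\chi^2} \varphi_J \wedge \bar{\varphi}_J.
\end{equation}

At $P_0$ the $\varphi_J$ span all the forms of type $(\chi, 0)$. Indeed, let $\xi_1, \ldots, \xi_\chi$ be any $(1,0)$-forms at $P_0$. The second fundamental form is injective, so there are numbers $\lambda_j$ with $\sum_j \lambda_j b_{j\alpha} = \xi_\alpha$ for all $\alpha$. Then:
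$$\sum_J \lambda_{j_1} \cdots \lambda_{j_\chi}\, \varphi_J = \chi!\; \xi_1 \wedge \cdots \wedge \xi_\chi.$$

Finally, suppose that $e = q - \chi - d - s$ is nonnegative. Let $\theta$ be an invariant K\"ahler form on $\Ah$. Then $\sigma \wedge \gamma \wedge \theta^e$ is a nonzero strongly positive form of type $(q-\chi, q-\chi)$. By \eqref{equ-det} its product with $\det(\ii\,\Theta)$ is nonnegative at every point of $M$, and it is positive at $P_0$. So its integral over $M$ is positive. This contradicts \eqref{equ-vanish}. Hence $e < 0$, as required.
\end{proof}

\section{Geometric genus of irregular varieties} \label{sec-genus}
We now apply Theorem \ref{th-rank} to direct images of canonical bundles.

\subsection{Preliminaries on generic vanishing}
We need two known theorems. In the first, (a) is due to J. Koll\'ar (\cite{Kollar1, Kollar2}) and (b) to C. Hacon (\cite{Hacon}). Part (c) is the theorem of M. Green, R. Lazarsfeld and C. Simpson (\cite{GL2, Simpson}); for its version for direct images see \cite{HP, PPS}.

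\begin{Th} \label{th-GV}
Let $f: X \to A$ be a morphism from a smooth projective variety to an abelian variety, and let $\mathcal{E} = R^jf_*\omega_X$.
\begin{itemize}
\item[(a)] The sheaf $\mathcal{E}$ is torsion-free on $f(X)$. For a quotient map $p: A \to B$, the sheaf $R^jp_*(f_*\omega_X)$ is a direct summand of $R^j(p \circ f)_*\omega_X$.
\item[(b)] We have $\codim V^i(\mathcal{E}) \geq i$ for all $i$.
\item[(c)] Each irreducible component of $V^i(\mathcal{E})$ is a translate of an abelian subvariety of $\Ah$ by a torsion point.
\end{itemize}
\end{Th}

\begin{Th}[Pareschi-Popa] \label{th-PP}
Let $\cF$ be a coherent sheaf on $A$ with $\codim V^i(\cF) \geq i$ for all $i$.
\begin{itemize}
\item[(a)] An irreducible component of $V^0(\cF)$ of codimension $k$ is contained in $V^k(\cF)$ \textup{(\cite{PP-GV})}.
\item[(b)] Suppose $V^i(\cF) \neq \emptyset$ for some $i > 0$. Then $\chi(\cF)$ is at least the minimum of $\codim V^i(\cF) - i$ over all such $i$ \textup{(\cite{PP-CdF})}.
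\end{itemize}
\end{Th}

For $\cF$ as in Theorem \ref{th-PP}, the number $\chi(\cF)$ is the generic value of $h^0(\cF \otimes P)$. By semicontinuity:
\begin{equation} \label{equ-h0-chi}
h^0(\cF) \geq \chi(\cF) \geq 0.
\end{equation}

Let $L$ be a torsion line bundle on $X$. Then $\omega_X \otimes L$ is a direct summand of the direct image of the canonical bundle of a connected \'etale cyclic cover of $X$. So $\cF = f_*(\omega_X \otimes L)$ satisfies the hypothesis of Theorem \ref{th-PP}. It is torsion-free on $Y = f(X)$. The next lemma is a well-known consequence of Theorem \ref{th-GV}.

\begin{Lem} \label{lem-jump}
Let $\cF = f_*(\omega_X \otimes L)$ and $i > 0$. Then $V^i(\cF)$ is contained in a finite union of translates of subvarieties $K^\perp$ with $\delta(K) \geq i$.
\end{Lem}
\begin{proof}
Passing to the \'etale cover, we may assume that $L$ is trivial. A component of $V^i(\cF)$ has the form $P \otimes K^\perp$ with $P$ torsion. Put $p = p_K$. The sheaves $R^jp_*(\cF \otimes P)$ are direct summands of higher direct images of the canonical bundle of an \'etale cover of $X$. So they are torsion-free on $p(Y)$, and their twists by a general $Q \in \Pic^0(A/K)$ have no higher cohomology. The Leray spectral sequence gives:
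$$0 \neq H^i(A, \cF \otimes P \otimes p^*Q) = H^0(A/K, R^ip_*(\cF \otimes P) \otimes Q).$$
Thus $R^ip_*(\cF \otimes P)$ is nonzero. Being torsion-free, it is nonzero at the generic point of $p(Y)$. Hence the general fiber of $Y \to p(Y)$ has dimension at least $i$.
\end{proof}

\subsection{The main inequality}
Theorem \ref{THM-main} is the case of the following statement in which $f$ is the Albanese map.

\begin{Th}[Sections of a twisted canonical bundle] \label{th-main}
Let $f: X \to A$ be a morphism from a smooth projective variety to an abelian variety of dimension $q$. Suppose $Y = f(X)$ has dimension $d \geq 1$ and generates $A$. If $L$ is a torsion line bundle on $X$ with $H^0(X, \omega_X \otimes L) \neq 0$ then:
$$h^0(X, \omega_X \otimes L) \geq q - 2d + 1.$$
\end{Th}
\begin{proof}
We use induction on $q$. Suppose first that there is a nonzero abelian subvariety $K$ with $\dim(K) \leq 2\delta(K)$. If $p_K(Y)$ is a point then $K = A$. In this case $q \leq 2d$ and there is nothing to prove. Otherwise the induction hypothesis applies to $p_K \circ f$ and gives:
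$$h^0(X, \omega_X \otimes L) \geq (q - \dim(K)) - 2(d - \delta(K)) + 1 \geq q - 2d+1.$$
So we may assume that:
\begin{equation} \label{equ-nondeg}
\dim(K) > 2\delta(K) \quad \textup{for every nonzero abelian subvariety } K \subset A.
\end{equation}

Let $\cF = f_*(\omega_X \otimes L)$. We claim that $\chi(\cF) > 0$. If not, $V^0(\cF)$ is a nonempty proper subset of $\Ah$. Take a component of it, of codimension $k \geq 1$. By Theorem \ref{th-PP}(a) and Lemma \ref{lem-jump}, this component lies in a translate of some $K^\perp$ with $\delta(K) \geq k$. Then $K \neq 0$, and $\dim(K) = \codim(K^\perp) \leq k \leq \delta(K)$. This contradicts \eqref{equ-nondeg}.

By \eqref{equ-nondeg} and Lemma \ref{lem-sum} we have $\dim(Y+Y) = 2d$. Hence $\sigma \wedge \sigma \neq 0$ by Lemma \ref{lem-sigma}(c). By Lemma \ref{lem-jump} and Lemma \ref{lem-sigma}(b), the loci $V^i(\cF)$ with $i > 0$ lie in finitely many translates of abelian subvarieties on which $\sigma$ vanishes. So Theorem \ref{th-rank} applies with $\gamma = \sigma$ and $s = d$. It gives $\chi(\cF) \geq q - 2d+1$. The theorem now follows from \eqref{equ-h0-chi}.
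\end{proof}

\begin{Cor} \label{cor-pg}
If $\dim(X) = n \geq 2$ and $p_g(X) > 0$ then $p_g(X) \geq q(X) - 2n+3$.
\end{Cor}
\begin{proof}
Let $d$ be the Albanese dimension. If $d = 0$ then $q = 0$ and the claim is trivial. If $1 \leq d \leq n-1$ we apply Theorem \ref{th-main} with $L = \cO_X$. If $d = n$ then Lemma \ref{lem-wedge} gives $p_g \geq q-n+1 \geq q - 2n+3$.
\end{proof}

\begin{Cor} \label{cor-chi}
If $X$ has maximal Albanese dimension $n \geq 1$ and $\chi(\omega_X) > 0$ then $\chi(\omega_X) \geq q(X) - 2n+1$.
\end{Cor}
\begin{proof}
By the generic vanishing theorem (\cite{GL1}) we have $h^0(\omega_X \otimes L) = \chi(\omega_X)$ for all $L$ in a dense open subset of $\Pic^0(X)$. This subset contains a torsion point, to which we apply Theorem \ref{th-main}.
\end{proof}

\section{Holomorphic forms on threefolds} \label{sec-threefold}
In this section $X$ is a smooth projective threefold with $(h^{1,0}, h^{2,0}, h^{3,0}) = (q,a,b)$. By a {\it pencil of genus $g$} we mean a surjective morphism with connected fibers from $X$ to a smooth curve of genus $g$. We treat separately the threefolds with and without a pencil of genus at least $2$.

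\subsection{Threefolds with a pencil}
Let $\pi: X \to C$ be a pencil of genus $g \geq 2$. Let $r_1$ and $r_2$ be the irregularity and the geometric genus of a general fiber. Koll\'ar showed that $R^2\pi_*\omega_X = \omega_C$, and that for $j = 1,2$ we have $R^{2-j}\pi_*\omega_X = \omega_C \otimes W_j$, where $W_j$ is a nef vector bundle of rank $r_j$ (\cite{Kollar1, Kollar2}). Put:
$$t_j = h^1(C, \omega_C \otimes W_j) = h^0(C, W_j^*).$$

\begin{Lem} \label{lem-pencil}
We have $t_j \leq r_j$, and $\deg(W_j) = 0$ if $t_j = r_j$. Moreover:
\begin{align*}
q &= g + t_1, \\
a &= t_2 + t_1 + r_1(g-1) + \deg(W_1), \\
b &= t_2 + r_2(g-1) + \deg(W_2).
\end{align*}
\end{Lem}
\begin{proof}
Since $W_j$ is nef, a nonzero map $W_j \to \cO_C$ is surjective. So a nonzero section of $W_j^*$ vanishes nowhere. Hence $t_j \leq r_j$, and $W_j$ is trivial when equality holds. The formulas follow from $h^{p,0}(X) = h^{3-p}(X, \omega_X)$, the Leray spectral sequence and the Riemann-Roch theorem on $C$.
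\end{proof}

\subsection{Threefolds without a pencil}
\begin{Prop} \label{prop-no-pencil}
Suppose $q \geq 3$, $b > 0$ and $X$ has no pencil of genus at least $2$. Then $a \geq 2q-3$ and $b \geq q-2$.
\end{Prop}
\begin{proof}
By the Castelnuovo-de Franchis theorem, two independent holomorphic $1$-forms on $X$ have a nonzero wedge product. The cone of decomposable vectors in $\Lambda^2 H^0(\Omega^1_X)$ has dimension $2q-3$. It meets the kernel of the map to $H^0(\Omega^2_X)$ only at the origin, so $a \geq 2q-3$.

Let $f: X \to A$ be the Albanese map. Its image $Y$ has dimension $2$ or $3$. If $\dim(Y) = 3$ then $b \geq q-2$ by Lemma \ref{lem-wedge}. So let $\dim(Y) = 2$ and put $\cF = f_*\omega_X$.

If $V^i(\cF)$ is empty for all $i > 0$ then $\chi(\cF) = b > 0$. In this case Theorem \ref{th-rank} with $\gamma = 1$ gives $b \geq q-1$.

Otherwise we use Lemma \ref{lem-jump}. If $\delta(K) = 2$ then $K = A$, so $V^2(\cF)$ is finite. If $\delta(K) = 1$ then $p_K(Y)$ is a curve which generates $A/K$. Its geometric genus is at least $\dim(A/K)$, so our assumption on pencils forces $\dim(A/K) = 1$. Hence $\dim V^1(\cF) \leq 1$. Now Theorem \ref{th-PP}(b) and \eqref{equ-h0-chi} give $b \geq \chi(\cF) \geq q-2$.
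\end{proof}

\subsection{The list of triples}
\begin{Th}[Restrictions on the $h^{p,0}$ numbers of a threefold] \label{th-threefold}
The triple $(q,a,b)$ satisfies one of the conditions (1)--(4) in Theorem \ref{THM-triples}.
\end{Th}
\begin{proof}
If $q \leq 2$ then (1) always holds. So let $q \geq 3$, and let $d$ be the Albanese dimension.

Suppose $d = 1$. The Albanese map is then a pencil of genus $g = q$, and $t_1 = 0$. By Lemma \ref{lem-pencil}:
$$b - qt_2 = (r_2 - t_2)(q-1) + \deg(W_2) \in N_q.$$
In particular $b \in N_q$. If $r_1 > 0$ then $a \geq q-1$, and (1) holds. If $r_1 = 0$ then $a = t_2$, and (1) or (2) holds according as $a = 0$ or $a \geq 1$.

Now suppose $d \geq 2$. Lemma \ref{lem-wedge} gives $a \geq q-1$. So (1) holds unless $1 \leq b \leq q-2$, which we assume from now on. If $X$ has no pencil of genus at least $2$ then (3) holds by Proposition \ref{prop-no-pencil}.

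It remains to treat a pencil of genus $g \geq 2$. Since $b > 0$ we have $r_2 \geq 1$. Applying \eqref{equ-surface} to the general fiber, we get $r_2 \geq r_1 - 1$. By Lemma \ref{lem-pencil} we also have $q - g = t_1 \leq r_1$.

First let $r_1 \leq 1$. Then $b \geq t_2 + g - 1 \geq t_2 + q-2$. It follows that $b = q-2$, $t_2 = 0$, $g = q-1$ and $t_1 = r_1 = 1$. Hence $\deg(W_1) = 0$ and $a = q-1$. So (3) holds.

Next let $r_1 \geq 2$. Put:
$$m = (g-1)(r_1-1) = (g + r_1 - 3) + (g-2)(r_1-2) \geq q-3.$$
By Lemma \ref{lem-pencil}:
$$b \geq t_2 + m, \qquad a = t_2 + (q-1) + m + \deg(W_1) \geq 2q-4.$$
If $b = q-2$ then (3) holds. The only other possibility is $b = m = q-3$. Then $t_2 = 0$ and $r_1 = q-g = t_1$. So $\deg(W_1) = 0$ and $a = 2q-4$, which is (4).
\end{proof}

\section{Examples} \label{sec-examples}
Finally we show that all the values allowed by Theorems \ref{THM-pairs} and \ref{THM-triples} occur.

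\subsection{Covers of products of curves}
For a smooth projective curve $C$ of genus $g$ let $\cK(C)$ be the multiplicative group of $\C(C)$ modulo squares. An element $u \neq 1$ of $\cK(C)$ defines a connected double cover of $C$. If this cover has $\beta$ branch points, its anti-invariant holomorphic $1$-forms make up a space of dimension:
$$h(u) = g - 1 + \beta/2.$$
Every nonnegative integer which is at least $g-1$ occurs as $h(u)$ for some $u \neq 1$. We define polynomials:
$$G_1(t) = 1 + gt, \qquad G_u(t) = h(u)\,t \quad \textup{for } u \neq 1.$$

Let $C_1, \ldots, C_n$ be curves and let $\Lambda$ be a finite subgroup of $\cK(C_1) \times \cdots \times \cK(C_n)$. Adjoin to the function field of $C_1 \times \cdots \times C_n$ the square roots of the products $u_1 \cdots u_n$, for all $(u_1, \ldots, u_n) \in \Lambda$. Let $X_\Lambda$ be a smooth projective model of the resulting field.

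\begin{Lem} \label{lem-cover}
The $h^{p,0}$ numbers of $X_\Lambda$ are given by:
$$\sum_p h^{p,0}(X_\Lambda)\, t^p = \sum_{(u_1, \ldots, u_n) \in \Lambda} G_{u_1}(t) \cdots G_{u_n}(t).$$
\end{Lem}
\begin{proof}
Let $\Lambda_i$ be the projection of $\Lambda$ to $\cK(C_i)$, and let $\tilde{C}_i \to C_i$ be the corresponding Kummer cover. The Galois group of $\prod \tilde{C}_i$ over $\prod C_i$ has character group $\prod \Lambda_i$. The variety $X_\Lambda$ is birational to the quotient of $\prod \tilde{C}_i$ by the annihilator of $\Lambda$. Holomorphic forms on a smooth model of a finite quotient are the invariant forms upstairs (\cite{Freitag}). So they are the sum of the eigenspaces whose characters lie in $\Lambda$. The $u$-eigenspace of $H^0(\cO_{\tilde{C}_i}) \oplus H^0(\Omega^1_{\tilde{C}_i})$ has generating polynomial $G_u$. The lemma now follows from the K\"unneth formula.
\end{proof}

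\begin{Rem}
On $\PP^1$ the number $h(u)$ counts the integral points in the interior of the segment $[0, \beta/2]$. Below we remove an unwanted term from the sum by arranging that one of its factors has no such points. The same device controls the $h^{p,0}$ numbers of complete intersections in \cite{Kh} and \cite{KK}. On an elliptic curve an unramified cover plays this role. For covers of products of elliptic curves compare the example of L. Ein and R. Lazarsfeld in \cite{EL}.
\end{Rem}

\subsection{Irregularity and geometric genus}
\begin{Prop} \label{prop-exist-pairs}
Every pair $(q, p_g)$ allowed by Theorem \ref{THM-pairs} occurs in dimension $n$.
\end{Prop}
\begin{proof}
For $p_g = 0$ take the product of a curve of genus $q$ with $\PP^{n-1}$. Now let $p_g \geq 1$. Since $q \leq (p_g+1) + 2(n-2)$, we can write $q = g_1 + \cdots + g_{n-1}$ with $0 \leq g_1 \leq p_g+1$ and $0 \leq g_i \leq 2$ for $i \geq 2$. Take curves $C_i$ of genus $g_i$, and let $C_n = \PP^1$. Choose $u_i \neq 1$ with $h(u_1) = p_g$ and $h(u_i) = 1$ for $i \geq 2$. Let $\Lambda$ be generated by $(u_1, \ldots, u_n)$. The polynomial in Lemma \ref{lem-cover} is:
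$$(1+g_1t) \cdots (1+g_{n-1}t) + p_g\, t^n,$$
which has the required coefficients of $t$ and $t^n$.
\end{proof}

Taking $g_1 = p_g+1$ and $g_2 = \cdots = g_{n-1} = 2$, we see that Theorem \ref{THM-main} is sharp for every $d \geq 1$.

\subsection{Threefolds}
On $\PP^1$ put:
$$u = x(x-1)(x-2)(x-3), \qquad v = x(x-1)(x-2)(x-4).$$
Then $h(u) = h(v) = 1$ and $h(uv) = 0$. On an elliptic curve $E$ choose $u'$ with two branch points, and let $v'$ be its product with a nontrivial unramified element of $\cK(E)$. Again $h(u') = h(v') = 1$ and $h(u'v') = 0$. Below $C_g$ is a curve of genus $g$. The symbol $[k]$ stands for a nontrivial element with $h = k$, on the curve at hand.

\begin{Prop} \label{prop-exist-triples}
Every triple $(q,a,b)$ allowed by Theorem \ref{THM-triples} occurs.
\end{Prop}
\begin{proof}
We let $\Lambda$ be generated by the elements $e_1$, $e_2$ in the following table. A generator which would contain the symbol $[0]$ is left out. In the second row we put $c = b - qa$.

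\medskip
\begin{center}
\begin{tabular}{llll}
case & product of curves & $e_1$ & $e_2$ \\ \hline
(1) & $C_q \times \PP^1 \times \PP^1$ & $([a], u, 1)$ & $([b], v, u)$ \\
(2) & $C_q \times \PP^1 \times \PP^1$ & $(1, u, [a])$ & $([c], v, u)$ \\
(3), $a = q-1$ or $a \geq 2q-3$ & $C_{q-1} \times E \times \PP^1$ & $([a-q+1], u', 1)$ & $([b], v', u)$ \\
(3) or (4), $a = 2q-4$, $q \geq 4$ & $C_{q-2} \times C_2 \times \PP^1$ & none & $([b], [1], u)$
\end{tabular}
\end{center}
\medskip

The rows cover all the cases, because $2q-4 = q-1$ when $q = 3$. Each symbol $[k]$ that is used lies on a curve of genus at most $k+1$, so it exists. When both generators are present, their product contributes nothing in Lemma \ref{lem-cover}, since its second entry is $uv$ or $u'v'$. The four rows therefore give:
\begin{align*}
&(1+qt) + a\,t^2 + b\,t^3, \\
&(1+qt) + a\,t^2(1+qt) + c\,t^3, \\
&(1+(q-1)t)(1+t) + (a-q+1)\,t^2 + b\,t^3, \\
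&(1+(q-2)t)(1+2t) + b\,t^3.
\end{align*}
Each of these equals $1 + qt + at^2 + bt^3$.
\end{proof}

\begin{Ex}
Consider threefolds with $p_g = 1$. By Theorem \ref{THM-triples} they have $q \leq 4$. For $q \leq 2$ the number $h^{2,0}$ is arbitrary. For $q = 3$ it takes exactly the values $h^{2,0} \geq 2$. For $q = 4$ its only value is $4$. This last value is attained by a double cover of the product of two curves of genus $2$ with $\PP^1$.
\end{Ex}

\end{document}
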